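# The Optimal Dimension Dependence of Metropolis-Adjusted Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Metropolis-adjusted sampler leaves its target invariant for every potential, whether or not the assumptions used to tune it are true. We determine the price of this guarantee for smooth strongly log-concave targets on $\mathbb R^d$, at fixed condition number and from a warm start. Up to logarithmic factors, the optimal number of energy and force evaluations among all samplers with this property is $d^{1/4}$. Among reversible chains with a bounded number of energy evaluations per step, which include Hamiltonian Monte Carlo with an arbitrary integrator, it is $d^{1/3}$. If the number of force evaluations per step is bounded too, it is $d^{1/2}$. The lower bounds persist when any fixed number of derivatives of the potential are bounded and derivatives of all orders can be queried. The first two upper bounds come from symmetric splitting schemes on an extended phase space. Since samplers without the guarantee can achieve $d^{o(1)}$, Metropolis adjustment costs a polynomial factor.

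**Key words.** Metropolis–Hastings, Hamiltonian Monte Carlo, symmetric splitting, query complexity, log-concave sampling

**AMS subject classifications.** 65C05, 65C40, 60J22, 68Q17

## 1. Introduction

This article concerns the cost of sampling the Gibbs measure

$$\mu_U(dx)=Z^{-1}e^{-U(x)}\,dx,\qquad x\in\mathbb R^d,\tag{1.1}$$

with Markov chains that leave it invariant. The potential $U$ is smooth. It is accessible through *energy evaluations*, which return $U(x)$, and *force evaluations*, which return $\nabla U(x)$. Cost is measured on the classes

$$\mathcal U_\kappa=\{U\in C^\infty:\ \kappa^{-1}I\preceq\nabla^2U\preceq I\},\qquad \mathcal U^r_\kappa=\{U\in\mathcal U_\kappa:\ \|\nabla^kU\|\le1\text{ for }3\le k\le r\},$$

where $\|\nabla^kU\|$ is the supremum of $|\nabla^kU(x)[u,\dots,u]|$ over points $x$ and unit vectors $u$.

A Metropolis test separates correctness from speed. The chain preserves (1.1) for every $U$, and bounds on $\nabla^2U$ only determine how fast it mixes. We call such a sampler *exact*. The question addressed here is how slowly the cost of an exact sampler can grow with $d$.

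### 1.1. Scaling laws for adjusted integrators

For products of a fixed smooth density, the Metropolis-adjusted Langevin algorithm (MALA) needs of order $d^{1/3}$ force evaluations [17], and Hamiltonian Monte Carlo (HMC) with the leapfrog integrator needs $d^{1/4}$ [3]. Integrators of higher order lower these exponents.

On the whole of $\mathcal U_\kappa$, MALA mixes from a warm start in $\tilde O(\kappa\sqrt d)$ steps, and this is sharp for MALA [11, 21]. To our knowledge, $\sqrt d$ is the best dimension dependence proved for an exact sampler on this class. Chen and Gatmiry [9] obtain $d^{1/4}$ for HMC when the Hessian is Lipschitz in the Frobenius norm. Bou-Rabee [5] improves the dependence on $\kappa$ for an adjusted kinetic Langevin scheme under a Lipschitz Hessian, and leaves better dimension dependence as a problem. The lower bounds in [11, 13, 21] concern particular algorithms. They do not exclude gains from other integrators, memory, nonreversibility or adaptive trajectory lengths.

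### 1.2. Samplers that rely on a curvature bound

Much more is known when correctness is required only on $\mathcal U_\kappa$. Recent samplers cost $\tilde O(\kappa^{2/3}d^{1/3})$ [8] and, from a warm start, $\tilde O(\kappa^{1/2}d^{1/4})$ [7]. For $\kappa=2$ and a known minimizer, $d^{o(1)}$ evaluations give total variation error $1/10$ [16]. The best published lower bound for unrestricted algorithms is $\exp(\Omega(\log^{1/3}d))$ [22]. By [16], a polynomial lower bound for exact samplers has to use exactness itself.

### 1.3. Scope and main results

For fixed $\kappa\ge2$ and a warm start, we determine the optimal total cost in three classes of exact samplers, up to powers of $\log d$.

| Exact samplers | Optimal cost | Lower bound | Upper bound |
|---|---|---|---|
| All | $d^{1/4}$ | Theorem 4.1(i) | Theorem 3.1(i) |
| Reversible, polylogarithmically many energy evaluations per step | $d^{1/3}$ | Theorem 4.1(ii) | Theorem 3.1(ii) |
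| Reversible, polylogarithmically many evaluations of both kinds per step | $d^{1/2}$ | Theorem 4.1(ii) | MALA [11, 21] |

The upper bounds hold on $\mathcal U_\kappa$, and the lower bounds hold already on $\mathcal U_2^r$ for every fixed $r$. Thus MALA has the optimal exponent in its class. Moreover, no choice of integrator allows standard HMC, with a single test at the end of each trajectory, to reach $d^{1/4}$ on $\mathcal U_2^r$.

The algorithms resemble the schemes by which Leimkuhler and Sachs [15] discretize the generalized Langevin equation, and follow their A, B, O notation. In both cases one adds Gaussian variables to the phase space, splits the dynamics into exactly solvable pieces, and composes the pieces as a palindrome. Here the palindrome makes the proposal an involution, so that a Metropolis test applies. The lower bounds are formulated on an extended phase space as well. They therefore cover adjusted versions of the schemes in [15] for every memory kernel.

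Several ingredients are borrowed. The extended measure is that of the proximal sampler [14]. The idealized dynamics follows the proximal bouncy particle sampler [7] and the Boomerang sampler [4]. We claim neither this dynamics nor the two rates as such, which appear in [7, 8]. What is new in Theorem 3.1 is that an exact sampler attains them. Metropolis corrections of piecewise deterministic paths are studied in [10]. The convergence proof adapts test functions from [6, 12] and uses a weak Poincaré inequality, as in [1]. Oscillating potentials were used against particular chains in [11, 20], and Gaussian random potentials against adaptive queries in [22].

We do not determine the logarithmic factors or the optimal dependence on $\kappa$, and we report no numerical experiments. The rest of this section fixes the model and records the standard facts that we use.

### 1.4. Exact transitions on an extended phase space

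Let $(\mathcal Z,\nu)$ be a probability space that does not depend on $U$. It may hold momenta, thermostat variables or directions of motion. A *transition* is a randomized algorithm that receives $(x,z)\in\mathbb R^d\times\mathcal Z$, evaluates the energy and the force at adaptively chosen points, stops almost surely, and returns $(x',z')$. It may depend on $d$ and $\kappa$, and its computations are unrestricted.

**Definition 1.1.** A transition is *exact* if it preserves $\mu_U\otimes\nu$ for every smooth $U$ with $e^{-U}$ integrable. It is *reversible* if it satisfies detailed balance for all these measures. It *mixes on* $U$ if, whenever it is started from $\mu_0\otimes\nu$ with a probability measure $\mu_0\le3\mu_U$, the law of $x'$ is within total variation distance $1/10$ of $\mu_U$.

MALA, HMC with full or partial momentum refreshment, the No-U-Turn sampler, multiple-try methods and delayed rejection are exact. Compositions of exact transitions are exact, so an entire run of such a chain is itself one exact transition.

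### 1.5. Strongly log-concave measures

The following facts can be found in [2] and, for (iv), in [18].

**Proposition 1.2.** Let $V$ be smooth with $\nabla^2V\succeq\alpha I$, $\alpha>0$, and let $\varrho\propto e^{-V}$.

(i) $\operatorname{Var}_\varrho f\le\alpha^{-1}\int|\nabla f|^2d\varrho$. If $f$ is 1-Lipschitz, then $\varrho(f-\int f\,d\varrho\ge s)\le e^{-\alpha s^2/2}$ for $s\ge0$.

(ii) $W_2(\varrho',\varrho)\le\alpha^{-1}\|\nabla\log(\varrho'/\varrho)\|_{L^2(\varrho')}$ for every smooth positive density $\varrho'$.

(iii) Let $\phi$ be smooth and Lipschitz with mean zero. Then $-(\Delta-\nabla V\cdot\nabla)u=\phi$ has a smooth solution with
$$\int|\nabla u|^2d\varrho\le\alpha^{-1}\int\phi^2d\varrho,\qquad\int\|\nabla^2u\|_{\rm F}^2\,d\varrho\le\int\phi^2d\varrho,\qquad\|\nabla u\|_\infty\le\alpha^{-1}\|\nabla\phi\|_\infty.$$

(iv) The convolution $\varrho*N(0,h^2I)$ satisfies the hypothesis with $(\alpha^{-1}+h^2)^{-1}$ in place of $\alpha$.

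Throughout, $d$ is sufficiently large. Positive constants $C,c$ may change from line to line. They are absolute, except that in Section 4 and Appendix B they may depend on $r$.

## 2. Symmetric splitting proposals

In this section $U$ is any smooth potential with $e^{-U}$ integrable. The schemes have a stepsize $h>0$, a threshold $b\in(0,1]$ and integer parameters $n,K,N$.

### 2.1. Construction

Consider the extended measure

$$\Pi(dx\,dy)\propto\exp\Big(-U(x)-\frac{|y-x|^2}{2h^2}\Big)dx\,dy.$$

Under $\Pi$, the momentum $p=(y-x)/h$ is standard Gaussian and independent of $x\sim\mu_U$. The involution $\mathsf S(x,y)=(x,2x-y)$ preserves $\Pi$.

A *link* moves $x$ while $y$ stays fixed. It is built from three pieces.

**O.** Draw independent standard Gaussian vectors $G,G',v$ and set

$$\tilde x=y-h^2\nabla U(y)+hG,\qquad F=\nabla U(\tilde x)+hG',\qquad o=y-h^2F,$$
$$\xi=(x-o)/h,\qquad w(\xi)=U(o+h\xi)-h\langle F,\xi\rangle.\tag{2.1}$$

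If $(x,y)\sim\Pi$, completing the square shows that, given $(y,G,G')$, the pair $(\xi,v)$ has law

$$\Pi_w\propto\exp\big(-w(\xi)-\tfrac12|\xi|^2-\tfrac12|v|^2\big).$$

**A.** Follow the linear flow $(\xi,v)\mapsto(\xi\cos t+v\sin t,\ v\cos t-\xi\sin t)$. Its trajectories are called *orbits*.

**B.** Apply the *bounce* $v\mapsto v-2\langle v,\mathbf n\rangle\mathbf n$, where $\mathbf n=\nabla w(\xi)/|\nabla w(\xi)|$, or $\mathbf n=0$ if $\nabla w(\xi)=0$.

Both A and B preserve Lebesgue measure and $|\xi|^2+|v|^2$. A link performs O and then runs A for total time $\pi$, applying B at finitely many times. If it ends at $(\xi',v')$, it returns $x'=o+h\xi'$. With no bounces and with $F=\nabla U(y)$, a link followed by $\mathsf S$ would be one position Verlet step of size $2h$.

The *reversal* of a path is $t\mapsto(\xi(\pi-t),-v(\pi-t))$. The *slope* $\langle v,\nabla w(\xi)\rangle$ is the time derivative of $w$ along the path. Both reversal and a bounce change its sign. Hence a path and its reversal enter each bounce with the same slope.

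The intended rate of bounces is

$$\lambda=1+\ell/2,\qquad \ell=\text{the slope clipped to }[-b,b].\tag{2.2}$$

### 2.2. Implementation

We use two rules to draw the bounce times. Each produces a *record*, which is an increasing list of times, possibly with marks. Let $\rho$ be its density given the initial state, with respect to Lebesgue measure on the times and counting measure on the marks. Let $\rho^*$ be the same quantity for the reversed path.

**Thinning.** Draw a Poisson process of rate 2 on $(0,\pi)$. At each of its points, evaluate the force and bounce with probability $\lambda/2$. The record consists of all the points, marked as bounces or idle points. By the remark on slopes,

$$\rho=e^{-2\pi}\prod_{\rm bounces}\lambda\prod_{\rm idle}(2-\lambda),\qquad\frac{\rho^*}{\rho}=\prod_{\rm idle}\frac{2+\ell}{2-\ell}.\tag{2.3}$$

**Bisection.** Let $s$ be the time of the last bounce, or $0$ at the start. Let $W(t)$ be the value of $w$ along the current orbit, and put

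$$\Gamma(t)=\exp\big(-(t-s)-\tfrac12(W(t)-W(s))\big),\qquad s\le t\le\pi.$$

Draw $\upsilon$ uniformly from $(0,1)$. If $\upsilon\le\Gamma(\pi)$, there is no further bounce. Otherwise halve $[s,\pi]$ successively $N$ times, keeping the left half exactly when $\upsilon$ exceeds $\Gamma$ at the midpoint. Bounce at a uniform point of the last interval, and repeat. The record consists of the bounce times.

The function $\Gamma$ need not be monotone. In every case, the values of $\upsilon$ that lead to a given final interval form an interval, which is determined by $N+2$ values of $W$. So $\rho$ and $\rho^*$ can be computed exactly, with $O(N)$ energy evaluations for each segment of the path.

For either rule, the *ratio* of a link is

$$\mathsf r=e^{w(\xi)-w(\xi')}\rho^*/\rho.$$

> **Algorithm 1** (one step from $x$).
>
> 1. With probability $1/2$, return $x$. Otherwise draw $y\sim N(x,h^2I)$ and perform 2 or 3 with equal probability.
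> 2. *Local move.* Perform O. Return $o+hv$ with probability $\min\{1,e^{w(\xi)-w(v)}\}$, and otherwise return $x$.
> 3. *Trajectory move.* Draw $k$ uniformly from $\{1,\dots,n\}$. Perform $k$ links, applying $\mathsf S$ between consecutive links. If a record would contain more than $K$ times, stop and return $x$. Otherwise return the final position $x_k$ with probability $\min\{1,\mathsf r_1\cdots\mathsf r_k\}$, and $x$ with the remaining probability.

By (2.1), the values of $U$ in the product of the factors $e^{w(\xi)-w(\xi')}$ telescope to $U(x)-U(x_k)$. With thinning, a step therefore needs at most two energy evaluations and $n(K+2)$ force evaluations. With bisection it needs $O(nKN)$ evaluations in total.

### 2.3. Exactness

**Proposition 2.1.** With either rule and any parameters, Algorithm 1 is exact and reversible.

*Proof.* We use the Metropolis rule for involutions [19]. If $\iota$ is a measure-preserving involution and a point with density $\mathsf p$ is moved by $\iota$ with probability $\min\{1,\mathsf p\circ\iota/\mathsf p\}$, then the accepted moves have the symmetric density $\min\{\mathsf p,\mathsf p\circ\iota\}$. This remains true if $\mathsf p$ has mass less than one and the missing mass counts as rejection.

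For the local move, $\iota$ exchanges $\xi$ and $v$.

For the trajectory move, fix $k$. A link with record $\sigma$ defines the map
$$(x,y,G,G',v,\sigma)\mapsto(x',y,G,G',-v',\pi-\sigma),$$
which is a measure-preserving involution. The sequence of links and maps $\mathsf S$ is a palindrome. Performing it and then reversing the order of the $k$ blocks $(G,G',v,\sigma)$ is therefore a measure-preserving involution $\iota$, which exchanges $x$ and $x_k$.

The density $\mathsf p$ is the product of the density of $\Pi$ at the initial point, the Gaussian densities, and the densities $\rho$. The map $\mathsf S$ leaves the density of $\Pi$ unchanged. A link multiplies the density of $\Pi\otimes N(0,I)$ at $(x,y,v)$ by $e^{w(\xi)-w(\xi')}$. Hence $\mathsf p\circ\iota/\mathsf p=\mathsf r_1\cdots\mathsf r_k$. ∎

## 3. Convergence analysis

Let $1\le\kappa\le d^{1/5}$, and let $C_0\ge1$ be the constant of Lemma 3.2 below. Put

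$$b=C_0h^2\sqrt{d\log d},\qquad n=\lceil12\sqrt\kappa/h\rceil,\qquad K=\lceil20\log d\rceil,\qquad N=\lceil3\log_2d\rceil.$$

For bisection, choose $h$ so that $b=1$. For thinning, choose $h=(\sqrt\kappa\,d)^{-1/3}/\log d$. In both cases

$$d^{-1}\le b\le1,\qquad h^2\sqrt d\le1,\qquad nK\le d,\qquad \kappa/(h^2d)=o(1).\tag{3.1}$$

For thinning we also have $nb^2\le C/\log^2d$.

**Theorem 3.1.** Let $U\in\mathcal U_\kappa$, and let the initial law satisfy $\mu_0\le d\,\mu_U$. After $C\log d$ steps of Algorithm 1, the law of the chain is within total variation distance $1/d$ of $\mu_U$. On every execution, one step uses

(i) with bisection, at most $C\kappa^{1/2}d^{1/4}\log^{9/4}d$ evaluations;

(ii) with thinning, at most $C\kappa^{2/3}d^{1/3}\log^2d$ force evaluations and two energy evaluations.

The counts follow from Section 2.2. To prove convergence, we show that an idealized link nearly reflects the momentum, deduce a weak Poincaré inequality, and transfer it to the two implementations. Norms and inner products of functions are those of $L^2(\Pi)$.

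### 3.1. The idealized link

Given $(y,G,G')$, call a state $(\xi,v)$ *good* if

$$|\xi|^2+|v|^2\le400d,\qquad|\nabla w(0)|\le20h^2\sqrt d,\tag{3.2}$$

and the slope lies in $[-b,b]$ on its whole orbit. A path is good if all its states are good. This property is invariant under reversal. Since $0\preceq\nabla^2w\preceq h^2I$, condition (3.2) implies that along the orbit

$$|\nabla w|\le40h^2\sqrt d,\qquad|W''|=|v^T\nabla^2w\,v-\langle\xi,\nabla w\rangle|\le1200h^2d\le d.\tag{3.3}$$

The *idealized link* bounces at rate (2.2), with no limit on the number of bounces. Let $R$ be the Markov operator on $(x,y)$ that moves to $(x',y)$ if the path is good and stays put otherwise. On a good path there is no clipping, so the bounce times have density

$$\rho_0=e^{-\pi}\,e^{(w(\xi)-w(\xi'))/2}\prod_{\rm bounces}\lambda.\tag{3.4}$$

Thus $e^{-w(\xi)}\rho_0$ is invariant under reversal, and $R$ is self-adjoint and preserves $\Pi$.

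**Lemma 3.2.** If $C_0$ is a sufficiently large absolute constant, the following hold.

(i) For $(x,y)\sim\Pi$, the path of the idealized link is good with probability at least $1-Cd^{-20}$.

(ii) For a bounded vector field $\beta$, the function $g(x,y)=\langle\beta(y),p-\mathbb E[p\mid y]\rangle$ satisfies
$$\|(I+R)g\|^2\le Cd^{-1}\|\beta\|^2+Cd^{-10}\|\beta\|_\infty^2.$$

The proof is in Appendix A.

### 3.2. A weak Poincaré inequality

Let $S$ be the operator of composition with $\mathsf S$. Start from $(x_0,y_0)\sim\Pi$ and perform $k$ steps of $R$ separated by $\mathsf S$, with $k$ uniform on $\{1,\dots,n\}$. We call this the *idealized trajectory*, and put $\mathcal D(f)=\mathbb E(f(x_k)-f(x_0))^2$.

**Proposition 3.3.** Let $f$ be a bounded function of $x$ with mean zero, and let $\phi(y)=\mathbb E[f\mid y]$. Then

$$\|f\|^2\le C\big(\|f-\phi\|^2+\mathcal D(f)+d^{-8}\|f\|_\infty^2\big).$$

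*Proof.* Write the marginal density of $y$ as $e^{-U_h}$. Then $\nabla^2U_h\succeq(2\kappa)^{-1}I$ by Proposition 1.2(iv), and $\mathbb E[p\mid y]=h\nabla U_h(y)$. Given $y$, the law of $p$ satisfies the hypothesis of Proposition 1.2 with $\alpha=1$. Hence $\nabla\phi=-h^{-1}\operatorname{Cov}(f,p\mid y)$ is bounded by $\|f\|_\infty/h$.

Let $u$ solve $-(\Delta-\nabla U_h\cdot\nabla)u=\phi$, and put $\beta=\nabla u/h$. By Proposition 1.2(iii) and (3.1),

$$\|\beta\|\le\sqrt{2\kappa}\,\|\phi\|/h,\qquad h\|\nabla\beta\|\le\|\phi\|,\qquad\|\beta\|_\infty\le d\|f\|_\infty.$$

The function $g$ of Lemma 3.2 therefore satisfies

$$\|g\|\le\|\beta\|\le\sqrt{2\kappa}\,\|f\|/h,\qquad\|(I+R)g\|\le\tfrac14\|f\|+Cd^{-4}\|f\|_\infty.\tag{3.5}$$

Let $\bar\beta(x)=\mathbb E[\beta(y)\mid x]$. The equation for $u$ gives

$$g=\langle\bar\beta,p\rangle+g_2-\phi,\qquad g_2=\langle\beta-\bar\beta,p\rangle-h\operatorname{div}\beta.$$

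For fixed $x$, the term $g_2$ is the Gaussian divergence of the field $p\mapsto\beta(x+hp)-\bar\beta(x)$. Integration by parts and the Gaussian Poincaré inequality give $\mathbb E[g_2\mid x]=0$ and

$$\|g_2\|^2\le\|\beta-\bar\beta\|^2+h^2\|\nabla\beta\|^2\le2h^2\|\nabla\beta\|^2\le2\|\phi\|^2.$$

The operator $S$ changes the sign of $\langle\bar\beta,p\rangle$ and fixes $f$. So $\psi=(I+S)g=(I+S)(g_2-\phi)$ satisfies

$$\|\psi\|\le5\|f\|,\qquad\langle f,\psi\rangle=-2\|\phi\|^2.\tag{3.6}$$

Now let $\bar f=n^{-1}\sum_{k=1}^n(SR)^kf$. An initial application of $\mathsf S$ does not change the law of $(x_0,x_k)$, so Jensen's inequality gives $\|f-\bar f\|^2\le\mathcal D(f)$. The sum telescopes in $(S-R)\bar f=S(I-SR)\bar f$, and thus $\|(S-R)\bar f\|\le2\|f\|/n$. Write $\psi=(S-R)g+(I+R)g$ and use self-adjointness, (3.5) and (3.6):

$$\begin{aligned}2\|\phi\|^2&=-\langle f-\bar f,\psi\rangle-\langle(S-R)\bar f,g\rangle-\langle\bar f,(I+R)g\rangle\\&\le\|f\|\Big(5\sqrt{\mathcal D(f)}+\tfrac14\|f\|+\tfrac14\|f\|+Cd^{-4}\|f\|_\infty\Big).\end{aligned}$$

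Finally, $\|\phi\|^2=\|f\|^2-\|f-\phi\|^2\ge\|f\|(\|f\|-\|f-\phi\|)$. Divide by $\|f\|$, rearrange and square. ∎

### 3.3. Proof of Theorem 3.1

Let $P$ be the operator of Algorithm 1 and let $\mathcal E(f)=\langle f,(I-P)f\rangle$. This is half the mean square change of $f$ in one stationary step. We bound the first two terms of Proposition 3.3 by $\mathcal E(f)$.

*The local move.* Given $y$, the proposal $o+hv$ is independent of $x$. So the mean square of $f(o+hv)-f(x)$ is at least $\|f-\phi\|^2$. The proposal is the point reached by A at time $\pi/2$, and from a good state it is accepted with probability at least $e^{-\pi/2}$. Lemma 3.2(i) gives

$$\|f-\phi\|^2\le C\mathcal E(f)+Cd^{-20}\|f\|_\infty^2.\tag{3.7}$$

*The trajectory move.* Generate the idealized trajectory by thinning. Every link starts from $\Pi$, and it has more than $K$ Poisson points with probability at most $(2\pi)^K/K!\le d^{-20}$. Hence, with probability at least $1-Cd^{-19}$, all links are good and have at most $K$ points. We claim that, for both rules,

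$$\mathcal D(f)\le C\mathcal E(f)+Cd^{-19}\|f\|_\infty^2.\tag{3.8}$$

Consider bisection first. On a good orbit, $\Gamma$ is the survival function of the next idealized bounce. Bisection gives the event of no further bounce its idealized probability. It replaces the density $-\Gamma'$ by its averages over intervals of length at most $\pi2^{-N}$. Since $-\Gamma'=(1+W'/2)\Gamma$, the function $\log(-\Gamma')$ is $2d$-Lipschitz by (3.3).

On good trajectories with at most $K$ bounces per link, the densities $\mathsf p$ and $\mathsf p\circ\iota$ of Proposition 2.1 are therefore within a factor $\exp(2\pi d\,2^{-N}nK)\le2$ of their idealized counterparts. These counterparts are equal, by (3.4). So the accepted moves have at least half the idealized density there, which proves (3.8).

With thinning, the proposal coincides with the idealized trajectory whenever all links are good and have at most $K$ points. By (2.3), the logarithm of $\mathsf r_1\cdots\mathsf r_k$ is then

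$$\Lambda=\sum_{\rm idle}\log\frac{2+\ell}{2-\ell}-\int\ell\,dt,$$

where the sum and the integral extend over all $k$ links. Define $\Lambda$ by this formula on all paths. The idle points have predictable intensity $1-\ell/2$. For fixed $k$ and $1\le\gamma\le1/b$, the exponential martingale of this point process gives $\mathbb E\exp(-\gamma\Lambda-\int\Theta\,dt)\le1$, where

$$\Theta=\gamma\ell+\Big(1-\frac\ell2\Big)\Big[\Big(\frac{2-\ell}{2+\ell}\Big)^{\gamma}-1\Big]\le C\gamma^2b^2.$$

The bound holds because $|\ell|\le b$ and the terms linear in $\ell$ cancel. With $\gamma=20\log d$ we get

$$\mathbb P(\Lambda<-1)\le\exp(-\gamma+C\gamma^2b^2n)\le Cd^{-20}.$$

So, outside an event of probability $Cd^{-19}$, the idealized endpoint is proposed and is accepted with probability at least $1/e$. This proves (3.8) for thinning.

*Conclusion.* Proposition 3.3, (3.7) and (3.8) give $\mathcal E(f)\ge c\|f\|^2-Cd^{-8}\|f\|_\infty^2$. Since $P$ is reversible and holds with probability at least $1/2$, we have $\|Pf\|^2\le\|f\|^2-\mathcal E(f)$. Let $f_t$ be the density of $\mu_0P^t$ relative to $\mu_U$, minus one. Then $f_{t+1}=Pf_t$ and $\|f_t\|_\infty\le d$, so

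$$\|f_t\|^2\le(1-c)^td^2+Cd^{-6}.$$

The total variation distance is at most $\|f_t\|/2$, and the theorem follows. ∎

## 4. Lower bounds for exact transitions

In this section a force evaluation may return all derivatives of $U$ of positive order at the query point.

**Theorem 4.1.** Fix $r\ge2$.

(i) If an exact transition mixes on every $U\in\mathcal U_2^r$, then for some $U\in\mathcal U_2^r$ its expected number of evaluations, from a stationary start, is at least $c\,d^{1/4}/\log d$.

(ii) Let $P$ be an exact reversible transition that makes at most $q\ge1$ force evaluations and at most $m\ge1$ energy evaluations. If $P^T$ mixes on every $U\in\mathcal U_2^r$, then
$$T^2q^3m\ge c\,d/\log^4d.$$

The hard potentials have their minimizer at the origin.

Part (ii) gives the last row of the table directly. It gives the middle row because $(Tq)^3\ge T^2q^3$.

The proof rests on the observation that an exact sampler must almost never climb a steep wall in the potential. It can therefore cross a thin slab only if its evaluations show that the slab contains no wall. We take a random potential that fluctuates at every scale and count the slabs for which such evidence can be collected.

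### 4.1. A random potential

Let $\omega_1,\dots,\omega_M$ be vectors with entries $\pm d^{-1/2}$ whose signs are unbiased and $2r$-wise independent when the index is uniform. Such a list exists with $d^{2r}\le M\le(2d)^{2r}$. To obtain one, evaluate each polynomial of degree less than $2r$ over a field of order $2^s\in[d,2d)$ at $d$ distinct points, and keep one bit of each value. Moments up to order $2r$ agree with those of independent signs. Hence, for unit vectors $u$ and $1\le k\le2r$,

$$\frac1M\sum_i\omega_i\omega_i^T=\frac Id,\qquad\frac1M\sum_i|\langle\omega_i,u\rangle|^k\le Cd^{-k/2}.\tag{4.1}$$

Put $J=\lfloor\log_2\sqrt d\rfloor$. A *cell* $Q=(i,l,j)$ consists of an index $i\le M$, a level $0\le l\le J$ and an integer $0\le j<2^l$. Its interval is $[j2^{-l},(j+1)2^{-l}]$ and its length is $|Q|=2^{-l}$. There are at most $2M\sqrt d$ cells. A point $x$ is *below* $Q$ if $\langle\omega_i,x\rangle\le j2^{-l}$, *above* $Q$ if $\langle\omega_i,x\rangle\ge(j+1)2^{-l}$, and *inside* $Q$ otherwise.

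Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1/4]$ and $1$ on $[3/4,\infty)$. For a vector $a=(a_Q)$ define

$$\Phi_Q(x)=|Q|^2\,\chi\big(\langle\omega_i,x\rangle/|Q|-j\big),\qquad U_a(x)=\tfrac38|x|^2+\langle a,\Phi(x)\rangle.$$

Every $U_a$ is smooth, has $e^{-U_a}$ integrable, and satisfies $\nabla U_a(0)=0$.

Let $\tau^2=d/(M\log^3d)$, and draw $(a,X)$ with density proportional to

$$\exp\big(-|a|^2/(2\tau^2)-U_a(x)\big).\tag{4.2}$$

Given $a$, the point $X$ has law $\mu_{U_a}$. Given $X$, the vector $a$ has law $N(-\tau^2\Phi(X),\tau^2I)$.

**Lemma 4.2.** With probability at least $1-1/d$,
$$\|\nabla^k\langle a,\Phi\rangle\|\le C/\sqrt{\log d}\qquad\text{for }2\le k\le r.$$

We call such a vector $a$ *regular*. In that case $U_a\in\mathcal U_2^r$. The proof is in Appendix B.

### 4.2. A bound on displacement

Run a transition on $U_a$ from $(X,Z)$, where $Z\sim\nu$ is independent of $(a,X)$. Let $X'$ be its final position. Write $[s]$ for the point of $[0,1]$ nearest to $s$, and put

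$$\Delta_i=\big|[\langle\omega_i,X'\rangle]-[\langle\omega_i,X\rangle]\big|.$$

Let $q$ and $m$ be the numbers of force and energy evaluations in this run, each replaced by 1 if it is zero. They may be random.

**Proposition 4.3.** For every exact transition, with probability at least $1-1/d$,

$$\frac1M\sum_i\Delta_i^4\le C\,\frac{q^3m\log^4d}{d}.\tag{4.3}$$

*Proof.* Choose $H=O(\log d)$ so that $4M\sqrt d\,e^{-H/4}\le1/d$. For a cell $Q$, let $e_Q$ be the corresponding coordinate vector and put $t_Q=H/|Q|^2$. Let $\mathbb P_t$ be the law of the experiment in which $(a,X,Z)$ is drawn as before, but the transition is run on $U_{a+te_Q}$. Thus $\mathbb P_0=\mathbb P$.

Let $A_Q^+$ be the event that $X$ is below $Q$ and $X'$ is above it. Let $A_Q^-$ be the event with the two sides exchanged. On either event we say that $Q$ is *crossed*.

*Step 1: walls are not climbed.* We claim that

$$\mathbb P_{t_Q}(A_Q^+)\le e^{-H},\qquad\mathbb P_{-t_Q}(A_Q^-)\le e^{-H}.\tag{4.4}$$

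Fix $a$ and let $V=U_{a+t_Qe_Q}$. Then $V=U_a$ below $Q$ and $V=U_a+H$ above $Q$. Let $k_V(x)$ be the probability, averaged over $Z$, that the transition on $V$ started at $x$ ends above $Q$. Exactness for $V$ gives

$$\int_{\rm below}e^{-U_a}k_V\le\int e^{-V}k_V=\int_{\rm above}e^{-V}\le e^{-H}\int e^{-U_a}.$$

Integrating against $e^{-|a|^2/(2\tau^2)}da$ proves the first inequality. For the second, $U_{a-t_Qe_Q}+H$ equals $U_a$ above $Q$ and $U_a+H$ below $Q$, so the same argument applies.

*Step 2: the information in a run.* Say that a force evaluation at $x$ *reads* the cells inside which $x$ lies. All derivatives of $U_a$ of positive order at $x$ are determined by the coefficients of these cells, and we reveal those coefficients. An energy evaluation reveals $\langle a,\Phi(x)\rangle$. The run therefore makes adaptive linear measurements of the coefficient vector.

Orthonormalize the measurement vectors in the order of their use, discarding dependent ones. This gives finitely many vectors $u_1,u_2,\dots$. Put

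$$L_Q=\sum_s\langle u_s,e_Q\rangle^2.$$

The sum of $L_Q$ over all cells is the number of vectors $u_s$, which is at most $m$ plus the number of cells read. A cell that has been read has $L_Q=1$. Therefore

$$\sum_{Q\text{ unread}}L_Q\le m.\tag{4.5}$$

Condition on $X$, $Z$ and the internal randomness of the transition. Under $\mathbb P_t$, the coefficient vector of the potential, plus $\tau^2\Phi(X)$, has law $N(te_Q,\tau^2I)$. Let $g_s$ be its component along $u_s$. The vector $u_s$ is determined by $g_1,\dots,g_{s-1}$ and is orthogonal to its predecessors. So, given the past, $g_s\sim N(t\langle u_s,e_Q\rangle,\tau^2)$. On the $\sigma$-field generated by the conditioning variables and the revealed answers, it follows that

$$\mathcal R_t:=\frac{d\mathbb P_t}{d\mathbb P}=\exp\Big(\frac t{\tau^2}\sum_s\langle u_s,e_Q\rangle g_s-\frac{t^2L_Q}{2\tau^2}\Big),\qquad\sqrt{\mathcal R_t\mathcal R_{-t}}=\exp\Big(-\frac{t^2L_Q}{2\tau^2}\Big).$$

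The events $E_Q^\pm=A_Q^\pm\cap\{L_Q\le\tau^2|Q|^4/(2H)\}$ belong to this $\sigma$-field, and on them $t_Q^2L_Q/(2\tau^2)\le H/4$. By the Cauchy–Schwarz inequality and (4.4),

$$\mathbb P(E_Q^\pm)\le e^{H/4}\,\mathbb E\big[\sqrt{\mathcal R_{t_Q}\mathcal R_{-t_Q}};E_Q^\pm\big]\le e^{H/4}\sqrt{\mathbb P_{t_Q}(E_Q^\pm)\,\mathbb P_{-t_Q}(E_Q^\pm)}\le e^{-H/4}.$$

By a union bound, with probability at least $1-1/d$ every crossed cell has $L_Q>\tau^2|Q|^4/(2H)$. On this event (4.5) gives

$$\sum_{Q\text{ crossed and unread}}|Q|^4\le2Hm/\tau^2.\tag{4.6}$$

*Step 3: counting cells.* Suppose that $\Delta_i\ge4q2^{-J}$. Choose $l\le J$ with $\Delta_i/(8q)<2^{-l}\le\Delta_i/(4q)$. At least $4q-2\ge2q$ cells with index $i$ and level $l$ are crossed. Each force evaluation reads at most one of them. So the index $i$ contributes at least $q(\Delta_i/(8q))^4$ to the left side of (4.6).

The remaining indices have $\Delta_i^4\le\Delta_i^2\le64q^2/d$. Hence

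$$\frac1M\sum_i\Delta_i^4\le8^4q^3\,\frac{2Hm}{M\tau^2}+\frac{64q^2}d.$$

Since $M\tau^2=d/\log^3d$, this proves (4.3). ∎

### 4.3. Proof of Theorem 4.1

Let $a$ be regular. Then $|\nabla U_a(x)-\frac34x|\le C|x|/\sqrt{\log d}$, and Proposition 1.2(ii) gives

$$W_2^2\big(N(0,\tfrac43I),\mu_{U_a}\big)\le Cd/\log d.$$

Project an optimal coupling onto $\omega_i$ and average over $i$, using (4.1). For all but a fraction $o(1)$ of the indices, the law of $\langle\omega_i,x\rangle$ under $\mu_{U_a}$ is then within $o(1)$ of $N(0,4/3)$ in $W_2$, uniformly in $a$. For these indices,

$$\mu_{U_a}(\langle\omega_i,x\rangle\le0)\ge0.49,\qquad\mu_{U_a}(\langle\omega_i,x\rangle\ge1)\ge0.19.$$

The measure $\mu_{U_a}$ conditioned on the first event is at most $3\mu_{U_a}$. A transition that mixes on $U_a$ carries it into the second event with probability at least $0.09$. From a stationary start, such a transition therefore satisfies

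$$\frac1M\sum_i\mathbb P(\Delta_i=1\mid a)\ge\frac1{25}.\tag{4.7}$$

*Part (i).* The left side of (4.3) lies in $[0,1]$. By (4.7), given any regular $a$, it is at least $1/50$ with probability at least $1/50$. By Lemma 4.2 and Proposition 4.3, with probability at least $1/60$ the vector $a$ is regular and $q^3m\ge cd/\log^4d$. On this event $\max\{q,m\}\ge c\,d^{1/4}/\log d$. Averaging over $a$ shows that some regular $a$ has the asserted expected cost.

*Part (ii).* We have $1-s^T\le T(1-s)$ on $[-1,1]$. By the spectral theorem, the mean square change of a function over $T$ steps of a stationary reversible chain is thus at most $T$ times its mean square change over one step. Apply this to each function $[\langle\omega_i,x\rangle]$, and average over $i$ and $a$. Use (4.7) for $P^T$, and use (4.3) with the Cauchy–Schwarz inequality for $P$. This gives

$$\frac1{26}\le T\Big(C\sqrt{q^3m/d}\,\log^2d+\frac1d\Big),$$

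which is the claim. ∎

**Remark 4.4.** Proposition 4.3 and part (i) use exactness only in (4.4). If invariance holds up to a total variation error of $e^{-H}$, the right sides of (4.4) are doubled and the proof goes through with a slightly larger $H$. Part (i) therefore also applies to transitions that are exact up to a sufficiently small inverse polynomial error.

## Appendix A. Proof of Lemma 3.2

### A.1. The initial state

Integration by parts gives $\mathbb E|\nabla U(x)|^2=\mathbb E\Delta U(x)\le d$. By Proposition 1.2(i), the vectors $\nabla U(x),p,G,G',v$ all have norm at most $2\sqrt d$, except with probability $5e^{-d/(2\kappa)}$. On this event, using $h\le1$, we obtain in turn

$$|\nabla U(y)|\le4\sqrt d,\qquad|\tilde x-y|\le6h\sqrt d,\qquad|F|\le12\sqrt d,\qquad|\xi|=|hF-p|\le14\sqrt d,$$

and $|\nabla w(0)|\le h|o-\tilde x|+h^2|G'|\le20h^2\sqrt d$. So (3.2) holds.

Take a grid $0=s_0<s_1<\dots$ of at most $Cd^2$ points in $[0,2\pi]$ with mesh at most $b/(2d)$. Suppose that (3.2) holds but the state is not good. By (3.3), there is a first grid point $s_k$ with $|W'(s_k)|>b/2$, and $|W(s_k)-W(0)|\le2\pi b\le2\pi$.

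On the set of states with a given $k$, the flow up to time $s_k$ therefore changes the density of $\Pi_w$ by a factor of at most $e^{2\pi}$. So this set has $\Pi_w$-measure at most

$$e^{2\pi}\,\Pi_w\big(|\langle v,\nabla w\rangle|>b/2,\ |\nabla w|\le40h^2\sqrt d\big)\le2e^{2\pi}\exp\Big(-\frac{b^2}{12800\,h^4d}\Big),$$

because $v$ is standard Gaussian and independent of $\xi$. Since $b^2=C_0^2h^4d\log d$, a large $C_0$ and a sum over $k$ show that the initial state is good with probability at least $1-Cd^{-20}$.

### A.2. The states after a bounce

Condition on $(y,G,G')$. Let $t_1<t_2<\dots$ be the bounce times and $\zeta_j$ the state just after $t_j$. For every function $\Psi\ge0$,

$$\mathbb E\sum_j2^j\,\mathbf 1\{\text{the path is good before }t_j\}\,\Psi(\zeta_j)\le e^{4\pi}\int\Psi\,d\Pi_w.\tag{A.1}$$

Indeed, the first $j$ times have density at most $(3/2)^j$ on a simplex of volume $\pi^j/j!$. For fixed times, the map from the initial state to $\zeta_j$ preserves Lebesgue measure and $|\xi|^2+|v|^2$. On the indicated event it changes $w$ by at most $\pi$. So the $j$th term is at most $e^\pi(3\pi)^j(j!)^{-1}\int\Psi\,d\Pi_w$, and (A.1) follows by summation.

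A path can cease to be good only at a bounce. Let $\Psi$ be the indicator of the states that are not good, average over $(y,G,G')$, and use Section A.1. This proves part (i).

### A.3. The error in the reflection

Fix $y$ with $|\nabla U(y)|\le4\sqrt d$ and a unit vector $e$. Until the last paragraph, expectations are conditional on $y$. Then $x$, $\tilde x$ and $G'$ are independent, and at the initial state

$$\nabla w(\xi)=h\big(\nabla U(x)-\nabla U(\tilde x)\big)-h^2G'.$$

The laws of $x$ and $\tilde x$ satisfy the hypothesis of Proposition 1.2 with $\alpha=h^{-2}$. The gradient of their log density ratio is $\pm(\nabla U(\cdot)-\nabla U(y))$. By part (ii) of that proposition, their $W_2$ distance is at most

$$h^2\big(\mathbb E|\tilde x-y|^2\big)^{1/2}\le5h^3\sqrt d\le5h.$$

So the means of the 1-Lipschitz function $\langle e,\nabla U\rangle$ under the two laws differ by at most $5h$. Its centered fourth moments are at most $Ch^4$, by part (i). Therefore

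$$\mathbb E\langle e,\nabla w(\xi)\rangle^4\le Ch^8.\tag{A.2}$$

A ball has the largest standard Gaussian measure when it is centered at the origin. Conditioning on $x$ and $\tilde x$ thus gives $\mathbb E|\nabla w(\xi)|^{-4}\le\mathbb E|h^2G'|^{-4}\le Ch^{-8}d^{-2}$. With (A.2) and the Cauchy–Schwarz inequality,

$$\mathbb E\langle e,\mathbf n\rangle^2\le C/d.\tag{A.3}$$

Put $p'=(y-x')/h$. We have $p=hF-\xi$ and $p'=hF-\xi'$, and integration by parts gives $\mathbb Ep=h\,\mathbb E\nabla U(x)$. Hence

$$p+p'-2\mathbb Ep=2h\big(F-\mathbb E\nabla U(x)\big)-(\xi+\xi').$$

The first term is $-2\,\mathbb E[\nabla w(\xi)\mid G,G']$. By (A.2), its component along $e$ has second moment at most $Ch^4\le C/d$.

For the second term, the flow A over time $\pi$ is $-I$, and so by linearity

$$\xi+\xi'=-2\sum_j\sin(t_j)\,\langle v(t_j-),\mathbf n_j\rangle\,\mathbf n_j.$$

Use $(\sum_jz_j)^2\le\sum_j2^jz_j^2$, and apply (A.1) with $\Psi=\langle v,\mathbf n\rangle^2\langle e,\mathbf n\rangle^2$, which a bounce does not change. Together with (A.3), this gives $\mathbb E[\langle e,\xi+\xi'\rangle^2;\text{ the path is good}]\le C/d$.

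Now remove the conditioning, taking $e$ parallel to $\beta(y)$. Let $x^+$ be the position after one step of $R$. By Jensen's inequality,

$$\|(I+R)g\|^2\le\mathbb E\big(g(x,y)+g(x^+,y)\big)^2.$$

The event that the path is good and $|\nabla U(y)|\le4\sqrt d$ contributes at most $C\|\beta\|^2/d$. Its complement has probability at most $Cd^{-20}$. Both $(x,y)$ and $(x^+,y)$ have law $\Pi$, and $\mathbb Eg^4\le C\|\beta\|_\infty^4$ by Proposition 1.2(i) applied given $y$. By the Cauchy–Schwarz inequality, the complement contributes at most $Cd^{-10}\|\beta\|_\infty^2$. This proves part (ii). ∎

## Appendix B. Proof of Lemma 4.2

Condition on $X$. Fix $2\le k\le r$, a point $x$ and a unit vector $u$. Then

$$D(x,u):=\nabla^k\langle a,\Phi\rangle(x)[u,\dots,u]=\sum_Qa_Q\gamma_Q,\qquad\gamma_Q=|Q|^{2-k}\chi^{(k)}\Big(\frac{[\langle\omega_i,x\rangle]}{|Q|}-j\Big)\langle\omega_i,u\rangle^k.$$

For each index and level, at most one $\gamma_Q$ is nonzero. Also $|Q|^{2-k}\le d^{(k-2)/2}$. By (4.1),

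$$\sum_Q|\gamma_Q|\le CJM/d,\qquad\sum_Q\gamma_Q^2\le CJM/d^2.$$

The $a_Q$ are independent Gaussians with variance $\tau^2$ and with means in $[-\tau^2,0]$. So $D(x,u)$ is Gaussian, with mean at most $C/\log^2d$ in absolute value and variance at most $C/(d\log^2d)$. For every sufficiently large constant $C_1$,

$$\mathbb P\big(|D(x,u)|>C_1/\sqrt{\log d}\big)\le2\exp(-c\,C_1^2\,d\log d).\tag{B.1}$$

It remains to make the bound uniform in $(x,u)$. Since $\tau\le d^{-3/2}$, we have $\max_Q|a_Q|\le1$ except with probability $e^{-d}$. On this event, $D$ is a Lipschitz function of $u$ and of the vector $([\langle\omega_i,x\rangle])_{i\le M}$ in the maximum norm, with constant at most $d^{C_2}$ for some integer $C_2=C_2(r)$.

Put $\epsilon=d^{-C_2-1}$. The hyperplanes $\langle\omega_i,x\rangle=s$ with $s\in\epsilon\mathbb Z\cap[0,1]$ number at most $2M/\epsilon$. They cut $\mathbb R^d$ into at most $(1+2M/\epsilon)^d$ regions. On the closure of a region, each $[\langle\omega_i,x\rangle]$ varies by at most $\epsilon$.

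Choose one point in each region, and an $\epsilon$-net of the unit sphere with at most $(3/\epsilon)^d$ points. This gives $\exp(O(d\log d))$ pairs $(x,u)$, and every value of $D$ is within $2/d$ of its value at one of them. A union bound in (B.1) over these pairs and over $k$, with $C_1$ large, completes the proof. ∎
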